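\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\Mab}{\operatorname{Mab}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\pagestyle{plain}

\title{K-stability of constant scalar curvature polarizations in almost all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

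\begin{abstract}
By comparing test configurations in different characteristics, we show that a
polarized algebraic manifold with a K\"ahler metric of constant scalar
curvature remains K-polystable, with a uniform constant, after reduction modulo
almost every prime. No condition is imposed on the automorphism group. More
generally, the best constant in the uniform K-polystability inequality for any
polarized manifold is the limit of the best constants for its reductions.
\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper, $M$ is a connected complex projective manifold of
dimension $n\geq 1$, and $L$ is a very ample line bundle on $M$. Choose a
finitely generated subring $\Lambda$ of $\C$ and a smooth projective
$\Lambda$-scheme $M_\Lambda$, with a very ample line bundle $L_\Lambda$, whose
base change to $\C$ is $(M,L)$. Every ring homomorphism
$$
\Lambda\;\to\; k
$$
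to an algebraically closed field, of any characteristic, gives a polarized
manifold $(M_k,L_k)$ over $k$. We say that a statement holds {\it for almost
all $k$} if there is $0\neq f\in\Lambda$ such that it holds whenever the image
of $f$ in $k$ is nonzero. The inclusion $\Lambda\subset\C$ is never excluded.
If $\Lambda$ lies in a number field, only finitely many characteristics are
excluded.

Let $(X,L)$ be a polarized manifold over an algebraically closed field $k$. By
a {\it test configuration} $(\cX,\cL)\to\A^1$ for $(X,L)$ (cf.\ Donaldson
\cite{D1}) we mean one in which $\cX$ is normal (cf.\ Li--Xu \cite{LX}) and
$\cL$ is a relatively ample $\Q$-line bundle, so that all exponents are
allowed. Let $N_m$ and $w_m$ be the dimension and the total weight of
$H^0(\cX_0,m\cL_0)$, with the sign convention of \cite{BHJ}. We write
$$
\frac{w_m}{mN_m}\;=\;F_0+F_1m^{-1}+\cdots,\qquad E:=F_0,\qquad \DF:=-2F_1 .
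$$
The pair $(X,L)$ is {\it K-polystable} if $\DF\geq 0$ for all test
configurations, with equality only when $\cX\cong X\times\A^1$. This property
is called K-stability in \cite{M2}.

Let $X^{\rm div}$ be the set of valuations $v=c\ord_P$, where $P$ is a prime
divisor on a normal birational model of $X$ and $c\in\Q_{\geq 0}$. By
\cite{BHJ} and \cite{BJ1}, test configurations correspond bijectively to the
functions on $X^{\rm div}$ of the form
$$
\vp(v)\;=\;\frac1m\,\max_i\,\{\lambda_i-v(s_i)\},
\leqno{(1.1)}
$$
where $\lambda_i\in\Q$ and the $s_i\in H^0(X,mL)$ are finitely many nonzero
sections without common zeros. Let $\cH=\cH(X)$ be the set of these functions.
We say that $\vp$ has {\it level $m$} if it can be written as in (1.1).

Let $T$ be a maximal torus of $\Aut(X,L)$, with cocharacter lattice $\ft_\Z$.
Take a basis $\{s_i\}$ of $H^0(X,L)$ consisting of weight vectors, of weights
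$\alpha_i$. For $\xi\in\ft_\Q:=\ft_\Z\otimes\Q$, put
$$
\vp_\xi(v)\;:=\;\max_i\,\{\langle\alpha_i,\xi\rangle-v(s_i)\}.
$$
For $\xi\in\ft_\Z$ this is a product configuration, denoted by
$(\cX_\xi,\cL_\xi)$. Let $\cP\subset\cH$ be the set of all $\vp_\xi$, for all
$T$. It contains the rational constants, because $\Aut(X,L)$ contains the
scalars. We measure the distance from $\vp$ to the product configurations by
$$
\|\vp\|:=E^+(\vp)-E(\vp),\qquad
E^+(\vp):=\inf\{E(\rho)\,;\,\rho\in\cP,\ \rho\geq\vp\}.
\leqno{(1.2)}
$$
If the identity component of $\Aut(X,L)$ consists of scalars, $\|\vp\|$ is the
non-Archimedean $J$-functional of \cite{BHJ}. In general it is comparable to
the distance used in \cite{BJ3}; see (3.7) below. Finally, put
$$
\sigma(X,L)\;:=\;\sup\{\sigma\in\mathbb{R}\,;\,
\DF(\vp)\geq\sigma\|\vp\|\text{ for all }\vp\in\cH\},
$$
where $\sup\emptyset=-\infty$. We shall prove the following:

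\medskip\noindent
{\bf Main Theorem.}
{\em {\rm (a)} Suppose that $c_1(L)$ contains a K\"ahler metric of constant
scalar curvature. Then $(M_k,L_k)$ is K-polystable for almost all $k$.
Moreover, there is a constant $\sigma>0$ such that, for almost all $k$, every
test configuration $\vp$ for $(M_k,L_k)$ satisfies
$$
\DF(\vp)\;\geq\;\sigma\,\|\vp\| .
$$
{\rm (b)} Let $(M,L)$ be arbitrary, and let $U$ be a neighborhood of
$\sigma(M,L)$ in $[-\infty,\infty]$. Then $\sigma(M_k,L_k)\in U$ for almost
all $k$.}

\medskip
Thus every constant smaller than the optimal complex constant $\sigma(M,L)$ can
be used in (a). We also obtain a converse.

\medskip\noindent
{\bf Corollary.}
{\em Suppose that $\Lambda$ lies in a number field. Then $c_1(L)$ contains a
K\"ahler metric of constant scalar curvature if and only if $\Aut^0(M,L)$ is
reductive and, for some $\sigma>0$, the reductions of $(M,L)$ at infinitely
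many primes satisfy $\sigma(M_k,L_k)\geq\sigma$.}

\medskip
For $k=\C$, the K-polystability in (a) is the main theorem of Mabuchi
\cite{M1}, \cite{M2}. It followed the work of Donaldson \cite{D2} and Stoppa
\cite{S}, and Berman--Darvas--Lu \cite{BDL} gave another proof. The uniform
inequality over $\C$ with arbitrary automorphisms is due to Boucksom--Jonsson
\cite{BJ3}, and we use it as an input. Its converse is due to Trusiani
\cite{T}, while K-polystability alone does not imply existence, by Liu
\cite{Liu}. These results concern characteristic zero, as do those of
Blum--Liu \cite{BL} and Dervan \cite{De} on stability in families. A relation
between constant scalar curvature and the stability of reductions was proposed
by Odaka \cite{O} in his arithmetic version of the Yau--Tian--Donaldson
conjecture. Part (a) gives the implication from the metric to stability at all
but finitely many primes.

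The theorem does not follow from spreading out alone. The test configurations
for $M_k$ have levels arbitrarily large compared with the characteristic, and
we can neither lift them to $\C$ nor resolve their singularities. We use test
ideals to replace such a configuration by one of a fixed level $m$, and
transfer only the latter to $\C$. This replacement gives no control of $\DF$.
Control is recovered by taking a log canonical model over $\C$ and transferring
an approximation of it back to $k$. All estimates are made relative to a
nearest product configuration. The errors are then proportional to $\|\vp\|$,
which is what allows automorphisms.

The replacement by a fixed level is Demailly's regularization, in the
non-Archimedean forms of \cite{BFJ} and \cite{GJKM}. Uniform approximation by
data of fixed level is also the idea behind \cite{BL}. The perturbation of a
test configuration by a small multiple of the log canonical divisor appears in
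Darvas--Zhang \cite{DZ}, and the minimal model program was applied to test
configurations in \cite{LX}.

\medskip\noindent
{\it Remark.} ``Almost all'' cannot be replaced by ``all''. For a prime $p$,
let $\mathcal{E}$ be the extension of $\mathcal{O}(1)$ by $\mathcal{O}(-1)$ on
$\PP^1_\Z$ with class $p\in\Z=H^1(\PP^1_\Z,\mathcal{O}(-2))$. The complex fiber
of $\PP(\mathcal{E})$ is $\PP^1\times\PP^1$. Its fiber at $p$ is the second
Hirzebruch surface, whose Futaki character is nonzero for every polarization.
Our proof gives no effective bound for the excluded primes. Nor do we prove
that a single prime would suffice in the Corollary.

\section{Two test configurations associated to $\vp$}

In this section, $(X,L)$ is a polarized manifold over an algebraically closed
field $k$, with $L$ very ample. We first recall some facts from
\cite[Sections 3--7]{BHJ} and \cite[Sections 2--3]{BJ1}, which hold in every
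characteristic. Put $V:=L^n$ and $\bar S:=-nK_X\cdot L^{n-1}/V$, and let $t$ be
the coordinate on $\A^1$.

Each $v\in X^{\rm div}$ extends to a divisorial valuation $\bar v$ of $k(X)(t)$
by $\bar v(\sum f_it^i):=\min\{v(f_i)+i\}$. A section $s\in H^0(X,mL)$ extends
to an invariant rational section $\bar s$ of $m\cL$. The function $\vp$ attached
to $(\cX,\cL)$ is characterized by
$$
\bar v(t^{-\lambda}\bar s)\;=\;v(s)+m\vp(v)-\lambda .
\leqno{(2.1)}
$$
Write $\cX_0=\sum c_QQ$. Each component $Q$ determines $v_Q\in X^{\rm div}$
with $\bar v_Q=c_Q^{-1}\ord_Q$, and we have a probability measure
$$
\mu_\vp\;:=\;V^{-1}\textstyle\sum_Q c_Q\,(Q\cdot\cL^n)\,\delta_{v_Q}.
$$
By normality, a section $t^{-\lambda}\bar s$ is regular as soon as it has no
pole along any $Q$. Hence (2.1) gives, for $\vp,\psi\in\cH$,
$$
\psi\leq\vp\ \text{ on }\operatorname{Supp}\mu_\vp
\quad\Longrightarrow\quad \psi\leq\vp\ \text{ on }X^{\rm div}.
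\leqno{(2.2)}
$$

Let $[\vp]$ denote the extension of $\cL$ to the canonical compactification of
$\cX$ over $\PP^1$. Intersection numbers are taken on a common birational
model, and pullbacks are omitted. Then $E(\vp)=[\vp]^{n+1}/((n+1)V)$. The
difference $D=[\psi]-[\vp]$ is a $\Q$-Cartier divisor supported in the central
fiber, with $\bar v(D)=\psi(v)-\vp(v)$. For every $\Q$-Cartier divisor $D$
supported there, and relatively nef $\mathcal{N}_i$, the Hodge index theorem
gives
$$
D^2\cdot\mathcal{N}_1\cdots\mathcal{N}_{n-1}\;\leq\;0 .
\leqno{(2.3)}
$$
From $(n+1)V\{E(\psi)-E(\vp)\}=\sum_{i=0}^nD\cdot[\vp]^i[\psi]^{n-i}$, we see
that $E$ is increasing, and that
\begin{align*}
E(\psi)-E(\vp)\;&\leq\;\int(\psi-\vp)\,d\mu_\vp
&&\text{for all $\vp,\psi$,}\tag{2.4}\\
\int(\psi-\vp)\,d\mu_\vp\;&\leq\;(n+1)\{E(\psi)-E(\vp)\}
&&\text{if $\vp\leq\psi$.}\tag{2.5}
\end{align*}

With $A_X$ the log discrepancy function, the non-Archimedean Mabuchi functional
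is
$$
\Mab(\vp)\;:=\;\int A_X\,d\mu_\vp+V^{-1}K_X\cdot[\vp]^n+\bar S\,E(\vp).
$$
We have $\DF\geq\Mab$, with equality exactly when $\cX_0$ is reduced. The
normalized base change $t\mapsto t^d$ multiplies the $\lambda_i$ in (1.1) by
$d$. It also multiplies the above intersection numbers, $\Mab$ and $\|\cdot\|$
by $d$, and it makes $\cX_0$ reduced when $d$ is sufficiently divisible. Hence
$\DF$ may be replaced by $\Mab$ in the definition of $\sigma(X,L)$.

Fix a maximal torus $T$. The functions $E(\vp_\xi)$ and $\Mab(\vp_\xi)$ are
$\Q$-linear in $\xi\in\ft_\Q$, since the total weights $w_m$ are. For
$s\in H^0(X,mL)$, let $\wt(s)$ be the set of weights of its nonzero
$T$-homogeneous components. Then
$$
\lambda-v(s)\leq m\vp_\xi(v)\text{ for all }v
\ \Longleftrightarrow\
\langle\alpha,\xi\rangle\geq\lambda\text{ for all }\alpha\in\wt(s).
\leqno{(2.6)}
$$
Indeed, after a base change making $\xi$ and $\lambda$ integral, both sides say
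that $t^{-\lambda}\bar s$ is regular on $\cX_\xi$. Since maximal tori are
conjugate, the function (1.1) satisfies
$$
E^+(\vp)=\inf_{g\in\Aut(X,L)}\ \inf\{E(\vp_\xi)\,;\,
\langle\alpha,\xi\rangle\geq\lambda_i
\text{ for all $i$ and }\alpha\in\wt(gs_i)\}.
\leqno{(2.7)}
$$

\medskip\noindent
{\bf Lemma 2.1.}
{\em The infimum in {\rm (1.2)} is attained, and $\|\vp\|=0$ only if
$\vp\in\cP$. If $\sigma(X,L)>0$, then $(X,L)$ is K-polystable.}

\medskip\noindent
{\em Proof.} Only finitely many sets $\wt(gs_i)$ occur. Thus (2.7) is the
infimum of a rational linear function over a finite union of rational
polyhedra. It is bounded below by $E(\vp)$, so it is attained at a rational
point. Let $\rho\in\cP$ attain it. If $\|\vp\|=0$, then $\rho=\vp$ on
$\operatorname{Supp}\mu_\vp$ by (2.5), and so $\rho=\vp$ by (2.2).

Suppose that $\sigma(X,L)>0$ and $\DF(\vp)=0$. Then $\Mab(\vp)=\|\vp\|=0$.
Hence $\cX_0$ is reduced and $\vp=\vp_\xi$ for some $T$ and $\xi\in\ft_\Q$. Let
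$m\cL$ be a line bundle, and let $s\in H^0(X,mL)$ have weight $\alpha$.
Applying (2.1) and (2.6) to the powers of $s$, we find
$$
\langle\alpha,\xi\rangle\;=\;\min\nolimits_Q\ord_Q(\bar s)\;\in\;\Z .
$$
So the filtration of $\bigoplus_jH^0(X,jmL)$ defined by $\cX$ comes from a
$\Z$-grading of this algebra. Its Rees algebra is then a polynomial ring in $t$
over a copy of the algebra, and $\cX\cong X\times\A^1$. \qed

\medskip
For the rest of this section, fix an integer $b>0$ such that
$$
K_X+bL\quad\text{and}\quad(b-n-1)L-K_X\quad\text{are globally generated.}
\leqno{(2.8)}
$$
Fix also $\xi\in\ft_\Z$, and put $\rho:=\vp_\xi$. Let $\cK_\xi$ be the relative
canonical bundle of the compactification of $\cX_\xi$, and define
$\kappa_\xi(v):=\bar v(\cK_\xi-K_X)$. If $\{s'_j\}$ is a basis of
$H^0(X,K_X+bL)$ consisting of weight vectors, of weights $\alpha'_j$, then
$$
\kappa_\xi(v)+b\,\vp_\xi(v)\;=\;\max_j\,\{\langle\alpha'_j,\xi\rangle-v(s'_j)\}.
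\leqno{(2.9)}
$$
Put $A_\xi:=A_X-\kappa_\xi$. The number $A_X(v)$ is the log discrepancy of
$\bar v$ for $(X\times\A^1,X\times 0)$. Hence $A_\xi(v)$ is its log discrepancy
for the smooth pair formed by $\cX_\xi$ and its central fiber. In particular
$A_\xi\geq 0$. We can write $\Mab=H+R$, where
$$
H(\vp):=\int A_\xi\,d\mu_\vp\;\geq 0,\qquad
R(\vp):=V^{-1}\cK_\xi\cdot[\vp]^n+\bar S\,E(\vp).
$$
Note that $H(\rho)=0$. The constant in the next lemma depends neither on $k$
nor on $\xi$.

\medskip\noindent
{\bf Lemma 2.2.}
{\em Let $\vp\leq\psi\leq\rho$ in $\cH$, and put $e:=E(\psi)-E(\vp)$ and
$\ell:=E(\rho)-E(\vp)$. Then
$$
|R(\psi)-R(\vp)|\;\leq\;\{2n(n+1)b+|\bar S|\}\sqrt{e\,\ell}.
$$}

\noindent
{\em Proof.} The divisors $D:=[\psi]-[\vp]$ and $D':=[\rho]-[\vp]$ are
effective, and $b[\rho]\pm\cK_\xi$ are relatively nef by (2.8). Hence
\begin{align*}
|\cK_\xi\cdot([\psi]^n-[\vp]^n)|
&\leq b\sum_{i=0}^{n-1}D\cdot[\rho][\vp]^i[\psi]^{n-1-i}
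\leq nb\,D\cdot[\rho][\vp]^{n-1}\\
&=nb\,\{D\cdot[\vp]^n+D\cdot D'\cdot[\vp]^{n-1}\},
\end{align*}
where the second inequality follows from (2.3). By (2.5),
$$
-D^2\cdot[\vp]^{n-1}=D\cdot[\vp]^n-D\cdot[\psi][\vp]^{n-1}
\leq D\cdot[\vp]^n\leq(n+1)Ve .
$$
In the same way $-D'^2\cdot[\vp]^{n-1}\leq(n+1)V\ell$. By (2.3) and the
Cauchy--Schwarz inequality, $|D\cdot D'\cdot[\vp]^{n-1}|\leq(n+1)V\sqrt{e\ell}$.
Since $e\leq\ell$, the lemma follows. \qed

\medskip
The first associated test configuration exists in every characteristic and has
a prescribed level.

\medskip\noindent
{\bf Lemma 2.3.}
{\em Let $\vp\in\cH$ satisfy $\vp\leq\rho$, and let $m>b$ be an integer. Then
there is $u\in\cH$ of level $m$ such that $\vp\leq u\leq\rho$ and
$$
u\;\leq\;\vp+\frac1m\,\{b(\rho-\vp)+A_\xi+1\}.
$$}

\noindent
{\em Proof.} Write $\vp=r^{-1}\max\{\lambda_i-v(s_i)\}$ with $\lambda_i\in\Z$,
after replacing the $s_i$ by powers. By (2.1) and $\vp\leq\rho$, the
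$t^{-\lambda_i}\bar s_i$ are regular sections of $r\cL_\xi$. They generate
$\fa\otimes r\cL_\xi$ for an invariant ideal $\fa$ on $\cX_\xi$, trivial off the
central fiber, and
$$
\bar v(\fa)\;=\;r\,\{\rho(v)-\vp(v)\}.
$$
Forgetting the action, $(\cX_\xi,\cL_\xi)$ is $(X,L)\times\A^1$. Let $\fb$ be
the ideal given by Lemma 5.1 for $j=m-b$. It is invariant and trivial off the
central fiber, and $\fb\otimes m\cL_\xi$ is globally generated by (2.8). By
invariance, this sheaf is generated by finitely many sections
$t^{-\lambda}\bar s$ with $s\in H^0(X,mL)$. So (2.1) shows that
$$
u(v)\;:=\;\rho(v)-m^{-1}\bar v(\fb)
$$
is an element of $\cH$ of level $m$, and clearly $u\leq\rho$. The log
discrepancy of $\bar v$ on $\cX_\xi$ is $A_\xi(v)+1$. Hence (5.1) reads
$$
0\;\leq\;u-\vp-\frac bm(\rho-\vp)\;\leq\;\frac{A_\xi+1}{m},
$$
which gives the remaining inequalities. \qed

\medskip
The second one is constructed over $\C$. For a rational number $0<\ep<1/b$ and
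$\vp\in\cH$, we put, over any $k$,
$$
\vp^\ep\;:=\;\vp+b\ep\,(\rho-\vp)\;\in\;\cH .
$$

\medskip\noindent
{\bf Lemma 2.4.}
{\em Let $k=\C$, and let $\vp\in\cH$ satisfy $\vp\leq\rho$. Then there is
$\theta\in\cH$ such that
$$
\vp^\ep\leq\theta\leq\rho,\qquad \theta\leq\vp^\ep+\ep A_\xi,\qquad
\ep H(\theta)\leq E(\theta)-E(\vp^\ep).
$$}

\noindent
{\em Proof.} Take a smooth equivariant model $\cY$, projective over $\A^1$,
that dominates $\cX_\xi$ and the test configuration of $\vp$, is isomorphic to
them off $t=0$, and whose central fiber has simple normal crossing support.
Define a divisor $\Gamma$ supported in $\cY_0$ by
$$
K_{\cY/\A^1}+\cY_{0,\rm red}-\cY_0\;=\;\cK_\xi+\Gamma .
$$
Then $\Gamma$ is effective and exceptional over $\cX_\xi$. The number
$A_\xi(v)-\bar v(\Gamma)$ is the log discrepancy of $\bar v$ for
$(\cY,\cY_{0,\rm red})$. Therefore
$$
\bar v(\Gamma)\leq A_\xi(v),\quad
\text{with equality if $v=v_Q$ for a component $Q$ of $\cY_0$.}
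\leqno{(2.10)}
$$
Put $\mathcal{D}:=[\vp^\ep]+\ep\Gamma$, which restricts to $L$ on the general
fiber. Since $\cY_0$ is a principal divisor, for small rational $\delta>0$ we
have
$$
\ep^{-1}\mathcal{D}\;\sim_\Q\;K_\cY+(\cY_{0,\rm red}-\delta\cY_0)
+\{(\ep^{-1}-b)[\vp]+(b[\rho]-\cK_\xi)\}.
$$
The term in braces is semiample. By Bertini's theorem, the right-hand side is
$\Q$-linearly equivalent to $K_\cY+\Delta$ for a klt pair $(\cY,\Delta)$, and
it is big over $\A^1$. By \cite[Theorem 1.2]{BCHM}, such a pair has a log
canonical model over $\A^1$. In other words, the section algebra of
$\mathcal{D}$ is finitely generated, its $\operatorname{Proj}$ is a normal
variety $\mathcal{Z}$, the birational map $\cY\dashrightarrow\mathcal{Z}$
extracts no divisor, and the polarization of $\mathcal{Z}$ is the pushforward
of $\mathcal{D}$.

The group $\C^*$ acts on the section algebra, so $\mathcal{Z}$ is a test
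configuration. Let $\theta\in\cH$ be its function. Its pluri-sections are those
of $\mathcal{D}$, and we compare them with those of three other line bundles by
means of (2.1). They contain the pluri-sections of the semiample bundle
$[\vp^\ep]$, so $\theta\geq\vp^\ep$. They are regular as pluri-sections of
$\cL_\xi$, because $\vp^\ep\leq\rho$ and $\Gamma$ is exceptional, so
$\theta\leq\rho$. They are regular as pluri-sections of $\mathcal{D}$, so
$$
\theta(v)\;\leq\;\vp^\ep(v)+\ep\,\bar v(\Gamma)\;\leq\;\vp^\ep(v)+\ep A_\xi(v).
$$
Each component of $\mathcal{Z}_0$ is the transform of a component $Q$ of
$\cY_0$. At $v=v_Q$ the first of these inequalities is an equality, since the
polarization is the pushforward of $\mathcal{D}$. So is the second, by (2.10).
Hence, by (2.4),
$$
\ep H(\theta)\;=\;\int(\theta-\vp^\ep)\,d\mu_\theta\;\leq\;E(\theta)-E(\vp^\ep),
$$
as claimed. \qed

\section{Proof of Main Theorem}

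In this section, we prove Main Theorem and the Corollary, using one proposition
whose proof is postponed to the next section.

We may replace $\Lambda$ by any larger finitely generated subring $\Lambda'$ of
$\C$. Indeed, given $0\neq f'\in\Lambda'$, Chevalley's theorem gives
$0\neq f\in\Lambda$ such that every homomorphism $\Lambda[1/f]\to k$ restricts
on $\Lambda$ to one that extends to $\Lambda'[1/f']$. By spreading out, we may
therefore assume the following. One integer $b$ satisfies (2.8) for all $M_k$.
The automorphisms of $(M_\Lambda,L_\Lambda)$ form an affine group scheme $G$ of
finite type over $\Lambda$. Finally, $G$ contains a split torus $T$ which is
maximal in every geometric fiber.

The lattice $\ft_\Z$ is now the same for all $k$, and we use the same symbols
$\vp_\xi$, $\cK_\xi$, $A_\xi$ on all fibers. The numbers $E(\vp_\xi)$ and
$\Mab(\vp_\xi)$ do not depend on $k$, being intersection numbers in a smooth
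projective family over $\Lambda$.

Let $u,\psi\in\cH(M_k)$ and $u',\psi'\in\cH(M)$. We say that $(u,\psi)$ {\it
matches} $(u',\psi')$ if the following hold for every $\xi\in\ft_\Z$:

\smallskip\noindent
(i) The intersection numbers formed from $[u]$, $[\psi]$, $[\vp_\xi]$,
$\cK_\xi$ equal those formed from $[u']$, $[\psi']$, $[\vp_\xi]$, $\cK_\xi$.

\smallskip\noindent
(ii) For real numbers $c_1,\dots,c_5$ with $c_5\geq 0$, the inequality
$$
c_1u+c_2\psi+c_3\vp_\xi+c_4\;\leq\;c_5A_\xi
$$
holds on $M_k^{\rm div}$ if and only if the same inequality for $(u',\psi')$
holds on $M^{\rm div}$.

\medskip\noindent
{\bf Proposition 3.1.}
{\em Fix $m\geq 1$. For almost all $k$, to every $u\in\cH(M_k)$ of level $m$ we
can associate $u'\in\cH(M)$ with $E^+(u')=E^+(u)$ and with the following
property. For every $\psi'\in\cH(M)$ of level $m$, there is $\psi\in\cH(M_k)$
such that $(u,\psi)$ matches $(u',\psi')$.}

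\medskip\noindent
{\em Proof of the lower bound in {\rm (b)}.} Let $\sigma_0$ be a real number
such that $\Mab\geq\sigma_0\|\cdot\|$ on $\cH(M)$. The linear function
$\Mab(\vp_\xi)$ is then nonnegative, hence zero. So $\Mab$ vanishes on $\cP$ in
every fiber.

Below, $C$ denotes various positive constants depending only on $n$, $b$,
$\bar S$ and $\sigma_0$. Let $m>b^2$ be a perfect square, put $\ep:=m^{-1/2}$,
and let $k$ be as in Proposition 3.1 for this $m$. Since $m$ can be taken
arbitrarily large, it suffices to show that
$$
\Mab(\vp)\;\geq\;(\sigma_0-C\sqrt\ep\,)\,\|\vp\|
\qquad\text{for all }\vp\in\cH(M_k).
\leqno{(3.1)}
$$

Put $\ell:=\|\vp\|$. If $\ell=0$, then $\vp\in\cP$ by Lemma 2.1, and (3.1)
holds. So we may assume that $\ell>0$, and also that
$\Mab(\vp)\leq\sigma_0\ell$. By Lemma 2.1, there is $\rho\in\cP$ with
$\rho\geq\vp$ and $E(\rho)-E(\vp)=\ell$. After applying an automorphism and a
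base change, we have $\rho=\vp_\xi$ with $\xi\in\ft_\Z$, and $\ell\geq 1$. We
define $H$ and $R$ by this $\xi$, both over $k$ and over $\C$. Since
$R(\rho)=0$, Lemma 2.2 gives $|R(\vp)|\leq C\ell$. Together with (2.5), this
yields
$$
H(\vp)\leq C\ell,\qquad I:=\int(\rho-\vp)\,d\mu_\vp\leq(n+1)\ell .
\leqno{(3.2)}
$$

Let $u$ be the function of level $m$ associated to $\vp$ by Lemma 2.3. By (2.4)
and (3.2),
$$
0\;\leq\;E(u)-E(\vp)\;\leq\;\int(u-\vp)\,d\mu_\vp\;\leq\;C\ep^2\ell .
\leqno{(3.3)}
$$
Let $u'\in\cH(M)$ be associated to $u$ by Proposition 3.1. Taking $\psi'=0$
there, we see that
$$
u'\leq\rho,\quad E(u')=E(u),\quad R(u')=R(u),\quad E((u')^\ep)=E(u^\ep).
$$
Let $\theta\in\cH(M)$ be associated to $u'$ by Lemma 2.4, so that
$u'\leq\theta\leq\rho$. We shall compare $\theta$ with $\vp$.

Let $\psi'$ be the function of level $m$ associated to $\theta$ by Lemma 2.3.
Then $\psi'\geq\theta$. Since $\rho-\theta\leq\rho-u'$, the upper bounds in
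Lemmas 2.3 and 2.4 give
$$
\psi'\;\leq\;u'+(\ep+\ep^2)\{b(\rho-u')+A_\xi\}+\ep^2 .
$$
By Proposition 3.1, there is $\psi\in\cH(M_k)$ with
$E(\psi)=E(\psi')\geq E(\theta)$ and
$$
\psi\;\leq\;u+(\ep+\ep^2)\{b(\rho-u)+A_\xi\}+\ep^2 .
$$
We integrate this inequality against $\mu_\vp$. Using $\rho-u\leq\rho-\vp$,
(2.4), (3.2) and (3.3), we obtain
$$
E(\theta)-E(\vp)\;\leq\;\int(\psi-\vp)\,d\mu_\vp
\;\leq\;\ep\,\{bI+H(\vp)\}+C\ep^2\ell .
\leqno{(3.4)}
$$
On the other hand, $u^\ep\geq\vp^\ep$, and
$\mu_{\vp^\ep}\geq(1-b\ep)^n\mu_\vp$ because
$[\vp^\ep]=(1-b\ep)[\vp]+b\ep[\rho]$. Hence (2.4) gives
\begin{align*}
E((u')^\ep)-E(\vp)\;&\geq\;E(\vp^\ep)-E(\vp)
\;\geq\;b\ep\int(\rho-\vp)\,d\mu_{\vp^\ep}\\
&\geq\;b\ep(1-b\ep)^nI\;\geq\;b\ep I-C\ep^2\ell .
\end{align*}
When we subtract this from (3.4), the terms $b\ep I$ cancel. The last
inequality of Lemma 2.4 then yields
$$
H(\theta)\;\leq\;\ep^{-1}\{E(\theta)-E((u')^\ep)\}\;\leq\;H(\vp)+C\ep\ell .
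$$

Next, (3.4) shows that $0\leq E(\theta)-E(u')\leq C\ep\ell$, and we have
$E(\rho)-E(u')\leq\ell$. We apply Lemma 2.2 to $\vp\leq u$ over $k$, using
(3.3), and to $u'\leq\theta$ over $\C$. This gives
$|R(\theta)-R(\vp)|\leq C\sqrt\ep\,\ell$. Thus
$$
\Mab(\theta)\;\leq\;\Mab(\vp)+C\sqrt\ep\,\ell .
\leqno{(3.5)}
$$

Finally, $E^+$ is increasing and $E^+(\vp)=E^+(\rho)=E(\rho)$. From
$\vp\leq u\leq\rho$ we get $E^+(u')=E^+(u)=E(\rho)$. From
$u'\leq\theta\leq\rho$ we then get $E^+(\theta)=E(\rho)$. Hence
$\|\theta\|=\ell-\{E(\theta)-E(\vp)\}$, and (3.4) gives
$$
(1-C\ep)\,\ell\;\leq\;\|\theta\|\;\leq\;\ell .
\leqno{(3.6)}
$$
Since $\theta$ is a test configuration over $\C$, we have
$\Mab(\theta)\geq\sigma_0\|\theta\|$. Combined with (3.5) and (3.6), this
proves (3.1). \qed

\medskip\noindent
{\em Proof of the upper bound in {\rm (b)}.} Let $\sigma_1>\sigma(M,L)$, and
choose a test configuration $(\cX,\cL)$ for $(M,L)$ whose function satisfies
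$\DF(\vp)<\sigma_1\|\vp\|$. Write $\vp$ as in (1.1), with the sections
$t^{-\lambda_i}\bar s_i$ generating $m\cL$. Enlarge $\Lambda$ so that these
data are defined over it. For almost all $k$ they give a normal test
configuration $\vp_k$ for $(M_k,L_k)$, and by generic flatness it has the same
$F_0$ and $F_1$. By Chevalley's theorem, the same tuples $(\wt(gs_i))_i$ occur
for $g\in G(k)$ as for $g\in G(\C)$, again for almost all $k$. Then
$\|\vp_k\|=\|\vp\|$ by (2.7), and so $\sigma(M_k,L_k)\leq\sigma_1$. \qed

\medskip\noindent
{\em Proof of {\rm (a)} and of the Corollary.} Over $\C$, the Darvas metric on
$\cH$ is given by (cf.\ \cite{BJ2})
$$
d_1(\vp,\psi)=\inf\{E(\vp)+E(\psi)-2E(\eta)\,;\,
\eta\in\cH,\ \eta\leq\vp,\ \eta\leq\psi\}.
$$
We use the following theorem: $c_1(L)$ contains a K\"ahler metric of constant
scalar curvature if and only if $\Aut^0(M,L)$ is reductive and
$\Mab(\vp)\geq\sigma\,d_1(\vp,\cP)$ on $\cH(M)$ for some $\sigma>0$. The ``only
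if'' part is contained in \cite[Theorem A]{BJ3}, and the ``if'' part in
\cite[Theorem A and Corollary B]{T}. Those papers allow real $\xi$ in $\cP$,
which does not change the distance, by density. We claim that
$$
d_1(\vp,\cP)\;\leq\;\|\vp\|\;\leq\;C_n\,d_1(\vp,\cP)
\leqno{(3.7)}
$$
for a constant $C_n$ depending only on $n$.

The first inequality is clear. For the second, put
$\mathrm{I}(\vp,\psi):=\int(\vp-\psi)(d\mu_\psi-d\mu_\vp)$. By
\cite[Section 3]{BJ1}, this symmetric function satisfies the triangle
inequality up to a factor depending only on $n$. If $\eta\leq\vp$, then
$\mathrm{I}(\vp,\eta)\leq(n+1)\{E(\vp)-E(\eta)\}$ by (2.5). It follows that
$\mathrm{I}\leq C_nd_1$. Now let $\rho\in\cP$. The measure $\mu_\rho$ is a Dirac
mass, so (2.2) gives $\vp\leq\rho+c$ with $c:=\int(\vp-\rho)\,d\mu_\rho$. By
(2.4),
$$
\|\vp\|\;\leq\;c+E(\rho)-E(\vp)\;\leq\;\mathrm{I}(\vp,\rho)
\;\leq\;C_n\,d_1(\vp,\rho),
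$$
which proves (3.7).

Thus the metric exists if and only if $\Aut^0(M,L)$ is reductive and
$\sigma(M,L)>0$. Part (a) now follows from (b) and Lemma 2.1. The Corollary
follows from (b), since a nonzero element of $\Lambda$ lies in only finitely
many primes when $\Lambda$ is contained in a number field. \qed

\section{Matching of test configurations of fixed level}

In this section, we prove Proposition 3.1. The sections in (1.1) vary in a
scheme of finite type. The numbers $\lambda_i$ do not, so we must check that
one stratification of this scheme serves for all of them and for all $\xi$.

After inverting an element of $\Lambda$, we may assume that the modules of
sections of $L$, $K_M+bL$ and $mL$ over $M_\Lambda$ commute with base change
and have bases consisting of $T$-weight vectors. Fix such bases for the first
two. Put $N:=\dim H^0(M,mL)$, and let $B$ be the $\Lambda$-scheme of $N$-tuples
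of nonzero sections of $mL$ without common zeros. It is open in an affine
space.

Every function of level $m$ over $k$ is given by a point of $B(k)$ and a vector
$\lambda\in\Q^N$. Indeed, order the terms of (1.1) by decreasing $\lambda_i$. A
section that is a linear combination of the preceding ones can be dropped, and
any term can be repeated.

For a point of $B\times_\Lambda B$, call the $2N$ sections that it represents,
together with the two fixed bases, the {\it marked sections}. An integral
locally closed subscheme $Z$ of $B\times_\Lambda B$ is called {\it good} if
there are a morphism
$$
Y\;\to\;M_\Lambda\times_\Lambda Z
$$
over $Z$ and finitely many divisors $P_a$ on $Y$ with the following properties:

\smallskip\noindent
(1) $Y$ is smooth and projective over $Z$, and the morphism is birational on
every geometric fiber.

\noindent
(2) Each intersection $P_J:=\bigcap_{a\in J}P_a$ is either empty, or smooth and
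surjective over $Z$ and of codimension $|J|$ in $Y$.

\noindent
(3) The divisors on $Y$ of the marked sections are integral combinations of the
$P_a$, and so is the Jacobian divisor of the morphism, which we write as
$\sum k_aP_a$.

\smallskip\noindent
A point of $B\times_\Lambda B$ over the generic point of
$\operatorname{Spec}\Lambda$ has residue field of characteristic zero. We take
a log resolution of the marked sections over that field and spread it out. This
shows that a dense open subset of the closure of the point is good. By
Noetherian induction, finitely many good subschemes $Z_1,\dots,Z_r$ cover the
generic fiber of $B\times_\Lambda B$. By Chevalley's theorem, they cover all of
$B\times_\Lambda B$ after an element of $\Lambda$ is inverted.

\medskip\noindent
{\bf Lemma 4.1.}
{\em Let $Z$ be good, and fix two vectors in $\Q^N$. The pair $(u,\psi)$ that
they define at a $k$-point of $Z$ matches the pair that they define at any
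$\C$-point of $Z$ lying over $\Lambda\subset\C$.}

\medskip\noindent
{\em Proof.} Fix $\xi\in\ft_\Z$. Let $z$ be a geometric point of $Z$, and let
$X$ be the corresponding fiber of $M_\Lambda$. By (2.9), each of the four
functions
$$
mu,\qquad m\psi,\qquad\vp_\xi,\qquad\kappa_\xi+b\vp_\xi
\leqno{(4.1)}
$$
has the form $\max\{\lambda_i-v(s_i)\}$, where the $s_i$ are marked sections
without common zeros and the $\lambda_i$ do not depend on $z$.

We first check (ii). For $v\in X^{\rm div}$, put $\nu_a:=v(P_{a,z})$. By (2),
the vector $\nu=(\nu_a)$ belongs to the set
$$
\Sigma:=\{\nu\,;\,\nu_a\in\Q_{\geq 0},\ P_J\neq\emptyset
\text{ for }J=\{a\,;\,\nu_a>0\}\,\},
$$
which does not depend on $z$. By (3), the values at $v$ of the functions (4.1)
are functions of $\nu$ that do not depend on $z$. A simple normal crossing pair
is log canonical in every characteristic, so
$$
A_X(v)\;\geq\;\textstyle\sum_a(k_a+1)\,\nu_a .
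$$
For each $\nu\in\Sigma$, equality holds for a monomial valuation with weights
$\nu$, and this valuation lies in $X^{\rm div}$. Since $c_5\geq 0$, the
inequality in (ii) holds on $X^{\rm div}$ if and only if it holds on $\Sigma$
with $A_X$ replaced by $\sum(k_a+1)\nu_a$. This condition does not depend on
$z$.

We next check (i). By a base change in $t$, we may assume that all $\lambda_i$
are integers. To each function in (4.1), with $\bar\lambda:=\max\lambda_i$,
attach the ideal
$$
\fa\;:=\;\textstyle\sum_i t^{\bar\lambda-\lambda_i}\,
\mathcal{O}(-\operatorname{div}s_i)
$$
on $Y\times\A^1$. It is trivial off $t=0$, and we extend it trivially to
$Y\times\PP^1$. On the fiber over $z$, the function equals
$\bar\lambda-\bar v(\fa)$. Let $\mathcal{W}$ be the blow-up of $Y\times\PP^1$
along the product of the four ideals.

By (2) and (3), these ideals are locally the pullbacks of monomial ideals under
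an \'etale map to $\A^{n+1}_Z$. The Rees algebra of a monomial ideal has a basis
of monomials over any base ring. Hence $\mathcal{W}$ is flat over $Z$, and its
formation commutes with base change. Each of the four ideals becomes an
invertible sheaf $\mathcal{O}(-D)$ on $\mathcal{W}$. If the corresponding $s_i$
are sections of $L'$, consider the line bundle
$$
L'+\bar\lambda\,\{t=0\}-D
$$
on $\mathcal{W}$. These four line bundles restrict on $\mathcal{W}_z$ to the
classes $m[u]$, $m[\psi]$, $[\vp_\xi]$ and $\cK_\xi+b[\vp_\xi]$, up to
birational pullback. Intersection numbers are unchanged by birational pullback,
and they are constant in a flat projective family over the connected base $Z$.
This proves (i). \qed

\medskip\noindent
{\em Proof of Proposition 3.1.} Define the {\it type} of
$x=(s_1,\dots,s_N)\in B(k)$ to be the pair of finite sets
\begin{gather*}
\{\,j\,;\,(x,y)\in Z_j(k)\text{ for some }y\in B(k)\,\},\\
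\{\,(\wt(gs_1),\dots,\wt(gs_N))\,;\,g\in G(k)\,\}.
\end{gather*}
There are finitely many possible types. Since $k$ is algebraically closed,
Chevalley's theorem shows that the type depends only on the underlying point of
the scheme $B$, and that the points of a given type form a constructible set.
We invert an element of $\Lambda$ so as to remove those of these sets which
miss the generic fiber of $B$. Then every type that occurs over some $k$ also
occurs at a $\C$-point of $B$ lying over $\Lambda\subset\C$.

Let $u\in\cH(M_k)$ be given by $x\in B(k)$ and $\lambda\in\Q^N$. Choose such a
$\C$-point $x'$ of the same type as $x$, and let $u'\in\cH(M)$ be given by $x'$
and $\lambda$. By (2.7) and the second half of the type, $E^+(u')=E^+(u)$.

Now let $\psi'\in\cH(M)$ be given by $y'\in B(\C)$ and $\lambda'\in\Q^N$. The
point $(x',y')$ lies in some $Z_j$. By the first half of the type, there is
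$y\in B(k)$ with $(x,y)\in Z_j(k)$. Let $\psi\in\cH(M_k)$ be given by $y$ and
$\lambda'$. Then $(u,\psi)$ matches $(u',\psi')$ by Lemma 4.1. \qed

\section{Appendix}

In this appendix, we supply the ideal used in Lemma 2.3. Its properties are
known (cf.\ \cite{La}, \cite{Mu}, \cite{GJKM}). We include the argument in
positive characteristic, because it is essential that the twist in (a) below
does not depend on the characteristic.

Let $X$ be a smooth projective variety of dimension $n$ over $k$, with a very
ample line bundle $L$. Put $W:=X\times\A^1$, and let $A_W$ be its log
discrepancy function.

\medskip\noindent
{\bf Lemma 5.1.}
{\em Let $r,j$ be positive integers, put $c:=j/r$, and let $\fa\neq 0$ be an
ideal on $W$ such that $\fa\otimes rL$ is globally generated. Then there is an
ideal $\fb$, trivial wherever $\fa$ is trivial and invariant under all
automorphisms of $W$ preserving $\fa$, with the following properties:

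\noindent
{\rm (a)} $\fb\otimes(K_X+(j+n+1)L)$ is globally generated.

\noindent
{\rm (b)} Every divisorial valuation $w$ with center on $W$ satisfies}
$$
c\,w(\fa)-A_W(w)\;\leq\;w(\fb)\;\leq\;c\,w(\fa).
\leqno{(5.1)}
$$

\noindent
{\em Proof.} In characteristic zero, take the multiplier ideal
$\fb:=\mathcal{J}(\fa^c)$; see \cite[Chapter 9]{La}. Then (a) follows from
Nadel vanishing and Castelnuovo--Mumford regularity, both relative to $\A^1$.
The first inequality in (5.1) follows from the definition of $\mathcal{J}$. The
second follows from subadditivity, which gives
$\fa^j\subset\mathcal{J}(\fa^j)\subset\fb^r$.

In characteristic $p$, let $\mathrm{F}$ be the Frobenius morphism and put
$q:=p^e$. Let $\operatorname{Tr}^e:\mathrm{F}^e_*\omega_W\to\omega_W$ be the
trace map, and define ideals $\fb_e$ by
$$
\fb_e\,\omega_W\;=\;
\operatorname{Tr}^e\bigl(\mathrm{F}^e_*(\fa^{\lceil cq\rceil}\omega_W)\bigr).
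$$
Since $W$ is smooth, $\fb_e$ is the smallest ideal whose $q$-th Frobenius power
contains $\fa^{\lceil cq\rceil}$, and these ideals increase with $e$
(cf.\ \cite[Section 2]{BMS}, \cite{Mu}). Let $\fb$ be their stable value, the
test ideal of $\fa^c$. The triviality and the invariance are clear. For large
$e$ we have $q\,w(\fb)\leq\lceil cq\rceil\,w(\fa)$, and letting $e\to\infty$
gives the second inequality in (5.1).

For the first inequality, we may assume that $w=\ord_P$. For a rational
$(n+1)$-form $\eta$, put $a(\eta):=\ord_P(\eta)+1$. The trace on rational forms
does not depend on the birational model. Take coordinates $y_0,\dots,y_n$ at a
general point of $P$, with $P=\{y_0=0\}$, and put
$\Omega:=\bigwedge_i dy_i/y_i$. Then $\operatorname{Tr}^e$ sends $y^\beta\Omega$
to $y^{\beta/q}\Omega$ if $q$ divides the multi-index $\beta$, and to $0$
otherwise. Hence $a(\operatorname{Tr}^e\eta)\geq a(\eta)/q$. If $\eta_0$
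generates $\omega_W$ at the center of $w$, then $a(h\eta_0)=w(h)+A_W(w)$.
Therefore
$$
w(\fb)+A_W(w)\;\geq\;q^{-1}\{\lceil cq\rceil\,w(\fa)+A_W(w)\}\;\geq\;c\,w(\fa).
$$

It remains to prove (a). Put $i:=r\lceil cq\rceil-jq$, so that $0\leq i<r$. The
sheaf $\fa^{\lceil cq\rceil}\otimes(jq+i)L$ is globally generated. By the
exactness of $\mathrm{F}^e_*$ and the projection formula, for large $e$ the
sheaf in (a) is a quotient of a direct sum of copies of
$\mathrm{F}^e_*(\omega_W(-iL))\otimes(n+1)L$. The latter is a direct sum of
copies of the pullback to $W$ of the sheaf
$$
\mathcal{G}\;:=\;\mathrm{F}^e_*(\omega_X(-iL))\otimes(n+1)L
$$
on $X$. For $1\leq s\leq n$ and large $e$, Serre vanishing gives
$$
H^s(X,\mathcal{G}(-sL))\;=\;H^s\bigl(X,K_X+\{q(n+1-s)-i\}L\bigr)\;=\;0 .
$$
Thus $\mathcal{G}$ is $0$-regular, hence globally generated, and (a)
follows. \qed

\end{document}
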